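# Inclusion dependencies are W[3]-hard to approximate within $K^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bläsius, Friedrich and Schirneck proved that detecting an inclusion dependency of size $K$ is W[3]-complete. We prove that, for every $\varepsilon>0$, it is already W[3]-hard to distinguish databases that have an inclusion dependency of size $K$ from those that have none of size at least $K^\varepsilon$. For binary databases the same gap problem is W[2]-complete. For general databases, approximation within any computable ratio is W[2]-hard, where only W[1]-hardness was known.

The main tool is a code of length $K$ in which any $K^\varepsilon$ positions suffice to recover every message symbol with two queries, one of them common to all symbols. The technique also shows that Clique is W[1]-hard to approximate within $K^{1-\varepsilon}$, improving the previous ratio $K^{o(1)}$. Finally, we answer the open question of Bläsius et al. on enumerating functional dependencies.

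## 1. Introduction

Let $\mathfrak r$ and $\mathfrak s$ be nonempty finite sets of rows, with column sets $R$ and $R'$. An *inclusion dependency* (IND) is a set $X\subseteq R$ together with an injection $\sigma:X\to R'$ such that, for every $r\in\mathfrak r$, some $s\in\mathfrak s$ satisfies $r[a]=s[\sigma(a)]$ for all $a\in X$. Its size is $|X|$.

Let $\operatorname{opt}(\mathfrak r,\mathfrak s)$ be the largest size of an IND. If $R=R'$, let $\operatorname{opt}_{\rm id}(\mathfrak r,\mathfrak s)$ be the largest size of an IND in which $\sigma$ is the identity.

Fix a maximization problem and a function $g$ with $g(K)\le K$. The *$(K,g(K))$-gap problem* has as input an instance and the parameter $K$. It asks us to distinguish $\operatorname{opt}\ge K$ from $\operatorname{opt}<g(K)$. Hardness always refers to deterministic fpt many-one reductions. We call a gap problem W[$t$]-complete if it is W[$t$]-hard and the exact problem "$\operatorname{opt}\ge K$?" lies in W[$t$]. W[$t$]-hardness of the gap problem excludes fpt approximation with ratio $K/g(K)$ unless FPT = W[$t$].

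### Previous results

**Exact detection.** Bläsius, Friedrich and Schirneck [1, Theorem 2] proved that deciding $\operatorname{opt}\ge K$ and deciding $\operatorname{opt}_{\rm id}\ge K$ are both W[3]-complete. Their reduction does not create a gap.

**Approximation.** Marx [2] proved that the maximum weight of a satisfying assignment of an antimonotone depth-3 formula is W[1]-hard to approximate within any computable ratio. The translation in [1] carries this over to INDs. To my knowledge, W[3]-hardness was not known for any constant ratio greater than 1.

**Clique.** Lin [3] proved W[1]-hardness for every constant ratio. Karthik and Khot [4] improved the ratio to $K^{o(1)}$, and Chen, Feng, Laekhanukit and Liu [5] gave a simpler proof. Larger ratios were excluded under stronger hypotheses such as Gap-ETH [6]. Avoiding that hypothesis has gained importance since the announced refutation of ETH (see [7, §1]).

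**Hitting Set.** For comparison, this minimization problem is known to be W[2]-hard to approximate within constant ratios [8]. Lin and Zheng [7] give a barrier to superconstant W[2]-hardness.

### New results

Our main theorem strengthens [1, Theorem 2] from exact detection to an almost linear approximation ratio.

**Theorem 1.** For every fixed $0<\varepsilon\le1$, the $(K,K^\varepsilon)$-gap problem for INDs is W[3]-complete. More generally, for every odd $t\ge3$, the $(K,K^\varepsilon)$-gap problem for the maximum weight of a satisfying assignment of an antimonotone $t$-normalized formula is W[$t$]-complete.

**Theorem 2.** If all database entries lie in $\{0,1\}$, then the $(K,K^\varepsilon)$-gap problem for INDs is W[2]-complete for every fixed $0<\varepsilon\le1$.

The next theorem raises Marx's lower bound from W[1] to W[2], for the same range of ratios.

**Theorem 3.** Let $g:\mathbb N\to\mathbb N$ be computable and unbounded, with $g(K)\le K$. The $(K,g(K))$-gap problem for INDs is W[2]-hard. For antimonotone $t$-normalized formulas with odd $t\ge3$, it is W[$t-1$]-hard.

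Theorems 1–3 hold for both $\operatorname{opt}$ and $\operatorname{opt}_{\rm id}$. The method of Theorem 1 also works at the first level of the hierarchy, where it improves [4, 5].

**Theorem 4.** For every fixed $0<\varepsilon\le1$, the $(K,K^\varepsilon)$-gap problem for Clique is W[1]-complete.

Finally, a short separate argument answers the open problem at the end of [1, §3.3].

**Theorem 5.** Enumerating all minimal nontrivial functional dependencies of a database is equivalent, under parsimonious reductions, to enumerating the minimal transversals of a single hypergraph.

### Method

Chen et al. [5] encode a $k$-tuple by linear forms. They decode it from a *star*, which consists of one central position and one neighbour in each of $k$ independent directions. Because the directions are independent, the ratio is only about $K^{1/k}$.

We keep the stars but index the positions by polynomials. A space of polynomials with bounded individual degrees grows little under multiplication by any one variable. This fact is familiar from constructions for sums of transcendental dilates [9]. Here it gives $k$ projections that each take at most $K^\varepsilon$ values, however large $k$ is.

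## 2. Preliminaries

Write $[n]=\{1,\dots,n\}$. The letter $f$ denotes a computable function, which may change from line to line. In all reductions we assume $2\le k\le n$, where $k$ is the source parameter and $n$ is the number of source variables or vertices. Other instances can be solved directly.

A *$t$-normalized formula* has $t$ alternating levels of gates above its literals, with a conjunction at the top. Gates of fan-in one are allowed. Conjunctions may be empty, while disjunctions are nonempty. The formula is *monotone* if all literals are positive and *antimonotone* if all are negative.

We identify an assignment with its set of true variables, and its weight is the size of that set. For a set $B$ of variables, put
$$\operatorname{miss}(B)=\bigwedge_{z\in B}\neg z .$$
An assignment $Y$ satisfies this formula exactly when $Y\cap B=\emptyset$. For odd $t$, every bottom gate of an antimonotone $t$-normalized formula has this form. We write $\operatorname{opt}(\varphi)$ for the largest weight of a satisfying assignment of $\varphi$.

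We use the following standard results [10, 11].

* Clique is W[1]-complete.
* Deciding whether a $t$-normalized formula has a satisfying assignment of weight $k$ is W[$t$]-complete for antimonotone formulas if $t\ge3$ is odd, and for monotone formulas if $t\ge2$ is even. The monotone case with $t=2$ is Hitting Set.
* Model checking of sentences $\exists x_1\cdots\exists x_m\forall y\,\theta$, with $\theta$ quantifier-free, on structures with unary and binary relations is in W[2]. The parameter is the length of the sentence.

We also use that exact IND detection lies in W[3] [1]. The following translation is due to [1] as well. We include a short proof.

**Lemma 6.** From an antimonotone 3-normalized formula $\varphi$, one can compute in polynomial time databases $\mathfrak r,\mathfrak s$ over a common column set with
$$\operatorname{opt}(\mathfrak r,\mathfrak s)=\operatorname{opt}_{\rm id}(\mathfrak r,\mathfrak s)=\operatorname{opt}(\varphi).$$

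*Proof.* Write $\varphi=\bigwedge_{i=1}^m\bigvee_j\operatorname{miss}(B_{ij})$, and take the variables as columns. For each $i$, put into $\mathfrak r$ the row $r_i$ whose entries all equal $i$. For each $i,j$, put into $\mathfrak s$ the row that equals $0$ on $B_{ij}$ and $i$ elsewhere. Add to both databases one common row whose entries are distinct new symbols.

Let $X\ne\emptyset$. The common row forces $\sigma$ to be the identity. The row $r_i$ agrees on $X$ with a row of $\mathfrak s$ exactly when $X\cap B_{ij}=\emptyset$ for some $j$. So the nonempty INDs are exactly the nonempty satisfying assignments. The empty set is feasible on both sides. ∎

## 3. The star code

Given maps $\pi_1,\dots,\pi_k$ on a finite set $P$, a *star* is a tuple $(p_0,p_1,\dots,p_k)$ of distinct elements of $P$ such that
$$\pi_\ell(p_\ell)=\pi_\ell(p_0)\qquad\text{for all }\ell\in[k].$$

**Lemma 7.** If each $\pi_\ell$ takes at most $L$ values, then every $Q\subseteq P$ with $|Q|>k^2L$ contains a star.

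*Proof.* Call $p\in Q$ *$\ell$-poor* if at most $k$ elements of $Q$, including $p$, have the value $\pi_\ell(p)$. For each $\ell$, at most $kL$ elements are $\ell$-poor. Hence some $p_0\in Q$ is not $\ell$-poor for any $\ell$. For every $\ell$ there are then at least $k$ candidates for $p_\ell$ in $Q\setminus\{p_0\}$. Choose distinct ones greedily. ∎

Let $\mathcal A_D$ be the space of polynomials in $\mathbb F_2[\xi_1,\dots,\xi_k]$ of degree less than $D$ in each variable. It has $2^{D^k}$ elements. The next lemma gives each element of $[n]$ so many names in a field that every $k$-tuple can be named generically.

**Lemma 8.** In time $f(k,D)\,n^{O(1)}$ one can construct a field $F$ of characteristic 2 with $|F|\le f(k,D)\,n$, and a map $\nu:F\to[n]$, with the following property. For every $x\in[n]^k$ there is $\alpha\in F^k$ such that

* $\nu(\alpha_\ell)=x_\ell$ for all $\ell\in[k]$, and
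* $w(\alpha)\neq0$ for all nonzero $w\in\mathcal A_D$.

*Proof.* Put $M=D\,2^{D^k}$. Take a field $F$ of characteristic 2 with $Mn\le|F|<2Mn$. An irreducible polynomial defining it can be found by exhaustive search in time $|F|^{O(1)}$. Choose $\nu$ so that every fibre has at least $M$ elements.

The product of all nonzero members of $\mathcal A_D$ is a nonzero polynomial of degree less than $M$ in each variable. It therefore cannot vanish on the whole grid $\nu^{-1}(x_1)\times\dots\times\nu^{-1}(x_k)$. Let $\alpha$ be a grid point at which it is nonzero. ∎

**Proposition 9 (star code).** Fix an integer $h\ge3$. Given $k$ and $n$, one can construct in time $f(k)\,n^{O(h)}$:

* a set $P$ of $K=2^{h^{k+1}}$ positions;
* an alphabet $\Sigma$ with $|\Sigma|\le f(k)\,n^h$;
* a family $\mathcal S$ of $(k+1)$-tuples of distinct positions;
* a map $d_{S,\ell}:\Sigma\times\Sigma\to[n]$ for each $S\in\mathcal S$ and $\ell\in[k]$.

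These objects satisfy:

1. Every set of at least $K^{2/h}$ positions contains a tuple from $\mathcal S$.
2. For every $x\in[n]^k$ there is a *codeword* $y:P\to\Sigma$ such that
$$d_{S,\ell}\bigl(y(p_0),y(p_\ell)\bigr)=x_\ell$$
for all $S=(p_0,\dots,p_k)\in\mathcal S$ and all $\ell\in[k]$.

*Proof.* **Positions.** Let $T$ be a further indeterminate, and put
$$P=\Bigl\{\,p=\sum_{j=0}^{h-1}w_jT^j:\ w_0,\dots,w_{h-1}\in\mathcal A_h\Bigr\}.$$
Then $|P|=(2^{h^k})^h=K$. Define $\pi_\ell$ by substituting $\xi_\ell$ for $T$:
$$\pi_\ell(p)=\sum_{j=0}^{h-1}w_j\,\xi_\ell^{\,j}.$$
Let $\mathcal S$ be the family of stars for these maps.

The polynomial $\pi_\ell(p)$ has degree at most $2h-2$ in $\xi_\ell$ and at most $h-1$ in every other variable. So the number of values of $\pi_\ell$ is at most
$$L=2^{(2h-1)h^{k-1}}=K^{2/h}\cdot2^{-h^{k-1}}.$$
We have $h^{k-1}\ge3^{k-1}\ge2k-1$ and $2^{2k-1}>k^2$. Thus $k^2L<K^{2/h}$, and Lemma 7 gives property 1.

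**Alphabet and decoders.** Take $F$ and $\nu$ from Lemma 8 with $D=h$, and fix a linear order on $F$. A symbol is a pair $(A,\eta)$, where $A\in F[T]$ has degree less than $h$ and $\eta$ is a map $P\times[k]\to[h]$. Thus
$$|\Sigma|=|F|^h\,h^{Kk}\le f(k)\,n^h .$$

For $S=(p_0,\dots,p_k)$, define $d_{S,\ell}\bigl((A,\eta),(A',\eta')\bigr)$ as follows. Let $i=\eta(p_\ell,\ell)$. If $A-A'$ is nonzero and has at least $i$ distinct roots in $F$, apply $\nu$ to its $i$-th smallest root and return the result. Otherwise return $1$. All these maps can be tabulated within the stated time.

**Codewords.** Given $x$, choose $\alpha$ as in Lemma 8. For $p=\sum_jw_jT^j$, put
$$A_p(T)=\sum_jw_j(\alpha)\,T^j .$$
Suppose that $p\ne p'$ and $\pi_\ell(p)=\pi_\ell(p')$. Some coefficient of $p-p'$ is a nonzero member of $\mathcal A_h$. It does not vanish at $\alpha$, so $A_p-A_{p'}\neq0$. On the other hand,
$$(A_p-A_{p'})(\alpha_\ell)=\bigl(\pi_\ell(p)-\pi_\ell(p')\bigr)(\alpha)=0 .$$
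So $\alpha_\ell$ is one of the at most $h-1$ distinct roots of $A_p-A_{p'}$ in $F$. Let $\eta_p(p',\ell)$ be its rank among them. Set all remaining values of $\eta_p$ to $1$.

With $y(p)=(A_p,\eta_p)$, the decoder $d_{S,\ell}$ returns $\nu(\alpha_\ell)=x_\ell$ on every star $S$. ∎

The following notation is used in the next two sections. Put $\Omega=P\times\Sigma$, and identify a partial map $y$ from $P$ to $\Sigma$ with its graph $Y\subseteq\Omega$. If $y$ is defined on all of $S=(p_0,\dots,p_k)\in\mathcal S$, let $x(S,y)\in[n]^k$ be the decoded tuple:
$$x(S,y)_\ell=d_{S,\ell}\bigl(y(p_0),y(p_\ell)\bigr).$$
This tuple is defined whether or not $y$ comes from a codeword. The reductions therefore never need to test membership in the code.

## 4. Proof of Theorem 1

Membership is known, and by Lemma 6 it suffices to prove hardness for formulas. Fix an odd $t\ge3$ and an integer $h\ge3$ with $2/h\le\varepsilon$. Let $\varphi_0$ be an antimonotone $t$-normalized formula on the variable set $[n]$, with parameter $k$.

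**Passing to tuples.** Build a formula $\varphi$ on the variables $[k]\times[n]$ as follows. Replace every bottom gate $\operatorname{miss}(B)$ of $\varphi_0$ by $\operatorname{miss}([k]\times B)$. Then add the conjuncts $\neg(\ell,u)\vee\neg(\ell',u)$ for all $u\in[n]$ and $\ell\ne\ell'$.

For $x\in[n]^k$, let $\Gamma(x)=\{(\ell,x_\ell):\ell\in[k]\}$. This set satisfies $\varphi$ exactly when the $x_\ell$ are distinct and $\{x_1,\dots,x_k\}$ satisfies $\varphi_0$. Hence $(\varphi_0,k)$ is a yes-instance if and only if some $\Gamma(x)$ satisfies $\varphi$. Write
$$\varphi=\bigwedge_i\bigvee_j\psi_{ij},$$
where each $\psi_{ij}$ is antimonotone and $(t-2)$-normalized.

**The reduction.** Take the code of Proposition 9. For $S=(p_0,\dots,p_k)\in\mathcal S$, $a\in\Sigma$ and $B\subseteq[k]\times[n]$, define
$$B^{S,a}=\bigl\{(p_\ell,b):\ \ell\in[k],\ b\in\Sigma,\ (\ell,d_{S,\ell}(a,b))\in B\bigr\}.$$
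Obtain $\psi_{ij}^{S,a}$ from $\psi_{ij}$ by replacing each bottom gate $\operatorname{miss}(B)$ by $\operatorname{miss}(B^{S,a})$.

The output formula $\Phi$ has variable set $\Omega$. It is the conjunction of all formulas
$$\neg(p,a)\vee\neg(p,b)\qquad(p\in P,\ a,b\in\Sigma,\ a\ne b)\tag{1}$$
and
$$\neg(p_0,a)\vee\bigvee_j\psi_{ij}^{S,a}\qquad(S=(p_0,\dots,p_k)\in\mathcal S,\ a\in\Sigma,\ \text{all }i).\tag{2}$$
After inserting gates of fan-in one, $\Phi$ is antimonotone and $t$-normalized. Since $|\mathcal S|\le K^{k+1}$, it can be computed in time $f(k)\,|\varphi_0|^{O(1)}n^{O(h)}$. The new parameter $K$ depends only on $k$.

**Correctness.** The assignments satisfying (1) are exactly the graphs $Y$ of partial maps $y$. Suppose that such a $y$ is defined on a star $S$.

For $a\ne y(p_0)$, the formulas (2) belonging to $(S,a)$ hold through their first literal. For $a=y(p_0)$, that literal is false, and for every $B$ we have
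$$Y\cap B^{S,a}=\emptyset\iff\Gamma(x(S,y))\cap B=\emptyset .$$
Consequently,
$$Y\text{ satisfies all formulas (2) belonging to }S\iff\Gamma(x(S,y))\text{ satisfies }\varphi.\tag{3}$$

Suppose that some $\Gamma(x)$ satisfies $\varphi$, and let $y$ be a codeword of $x$. Then $x(S,y)=x$ for every star $S$. By (3), $Y$ satisfies $\Phi$, so $\operatorname{opt}(\Phi)\ge K$.

Conversely, suppose that $Y$ satisfies $\Phi$ and $|Y|\ge K^{2/h}$. By (1) it is the graph of a partial map $y$, and by Proposition 9 the domain of $y$ contains a star $S$. By (3), $\Gamma(x(S,y))$ satisfies $\varphi$. Hence a no-instance yields $\operatorname{opt}(\Phi)<K^{2/h}\le K^\varepsilon$. ∎

## 5. Binary databases: proof of Theorem 2

**Membership.** View the databases as a structure whose elements are the rows and columns. Unary relations mark their types, and $\operatorname{One}(r,a)$ says that $r[a]=1$.

On $K$ columns, $\mathfrak s$ has at most $2^K$ different projected rows. So an IND of size $K$ exists if and only if there are distinct $a_1,\dots,a_K\in R$, distinct $b_1,\dots,b_K\in R'$, and rows $s_1,\dots,s_{2^K}\in\mathfrak s$ (repetitions allowed) such that
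$$\forall r\ \Bigl(r\in\mathfrak r\ \to\ \bigvee_{j=1}^{2^K}\bigwedge_{\ell=1}^K\bigl(\operatorname{One}(r,a_\ell)\leftrightarrow\operatorname{One}(s_j,b_\ell)\bigr)\Bigr).$$
This is a sentence of the form $\exists\cdots\exists\,\forall\,\theta$ whose length depends only on $K$. The exact problem is therefore in W[2]. For $\operatorname{opt}_{\rm id}$, add the conditions $a_\ell=b_\ell$.

**The reduction.** Let $\mathcal H$ be a Hitting Set instance on $[n]$ with parameter $k$. Fix $h\ge3$ with $3/h\le\varepsilon$, and take the code of Proposition 9.

Both databases have column set $\Omega$. Call each set $\{p\}\times\Sigma$ a *block*. For $S=(p_0,\dots,p_k)\in\mathcal S$, $a\in\Sigma$ and $E\in\mathcal H$, put
$$C(S,a,E)=\{(p_0,a)\}\cup\{(p_\ell,b):\ \ell\in[k],\ b\in\Sigma,\ d_{S,\ell}(a,b)\notin E\}.$$

* The rows of $\mathfrak r$ are the characteristic vectors of all singletons, all blocks and all sets $C(S,a,E)$.
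* The rows of $\mathfrak s$ are the characteristic vectors of all unions of at most $k$ blocks, including the empty union.

This takes fpt time. The positions of a star are distinct. So for every partial map $y$ defined on $S$,
$$|Y\cap C(S,a,E)|>k\iff y(p_0)=a\text{ and no entry of }x(S,y)\text{ lies in }E.\tag{4}$$

**Completeness.** Let $\{x_1,\dots,x_k\}$ be a hitting set, and let $y$ be a codeword of $x$. The set $Y$ contains one column from each block, so every 0/1 vector on $Y$ with at most $k$ ones occurs in $\mathfrak s$. Singleton rows and block rows have at most one 1 on $Y$. By (4), the other rows of $\mathfrak r$ have at most $k$ ones on $Y$. Hence $\operatorname{opt}_{\rm id}\ge K$.

**Soundness.** Let $(X,\sigma)$ be an IND with $|X|\ge K^{3/h}$. Distinct columns $z,z'\in X$ are mapped by $\sigma$ into distinct blocks. Otherwise the singleton row of $z$ could not be matched, since rows of $\mathfrak s$ are constant on blocks.

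It follows that every row of $\mathfrak s$ has at most $k$ ones on $\sigma(X)$. So every row of $\mathfrak r$ has at most $k$ ones on $X$. In particular, $X$ contains at most $k$ columns from each block. As $K^{1/h}=2^{h^k}\ge k$, the set $X$ meets at least $K^{2/h}$ blocks.

Choose one column of $X$ from each block that it meets. This gives a partial map $y$ whose domain contains a star $S$. Applying (4) with $a=y(p_0)$ shows that the entries of $x(S,y)$ hit every $E\in\mathcal H$. Hence a no-instance yields $\operatorname{opt}<K^{3/h}\le K^\varepsilon$. ∎

## 6. Arbitrary ratios: proof of Theorem 3

Like Marx [2], we let each position hold Reed–Solomon shares of the witness. In addition, each position holds a $1/k$ fraction of the witness in plain form, as in decentralized caching [12]. Any $k^2$ positions then hold almost the whole witness in plain form. The formula enumerates all possibilities for the remainder and uses the shares to dismiss the wrong ones.

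By Lemma 6 it suffices to treat formulas. Let $t\ge3$ be odd, and let $\varphi$ be a monotone $(t-1)$-normalized formula on $[n]$, with parameter $k$.

**Encoding.** Compute the least $K$ with $g(K)\ge k^2$. Then $K\ge k^2$. Let $F$ be the smallest prime field with more than $K$ elements, and regard $[K]$ as a subset of $F$. Let $b$ be the least positive multiple of $k^K$ with $|F|^b\ge n$. Then
$$|F|^b\le|F|^{k^K}n=f(k)\,n .$$

Fix a surjection $\nu:F^b\to[n]$. A matrix $z\in F^{k\times b}$ with rows $z_1,\dots,z_k$ *represents* the set $\{\nu(z_1),\dots,\nu(z_k)\}$. By monotonicity, $(\varphi,k)$ is a yes-instance exactly when some matrix represents a satisfying assignment.

Choose maps $\tau_1,\dots,\tau_b:[K]\to[k]$ so that each of the $k^K$ possible maps occurs equally often. Put $\Sigma=F^b\times F^b$. The *encoding* of $z$ assigns to each position $p\in[K]$ the symbol $(c_p,e_p)$ given by
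$$c_p[j]=\sum_{\ell=1}^kz_{\ell,j}\,p^{\ell-1},\qquad e_p[j]=z_{\tau_j(p),\,j}.$$

**Decoding.** Fix $Q\subseteq[K]$ with $|Q|=k^2$, and let $Q_0$ consist of its $k$ least elements. A cell $(\ell,j)$ is *covered* if $\tau_j(p)=\ell$ for some $p\in Q$. The set $U$ of uncovered cells is nonempty and satisfies
$$|U|=kb\,(1-1/k)^{k^2}\le kb\,e^{-k}\le b.$$

For an arbitrary $y=((c_p,e_p))_{p\in Q}\in\Sigma^Q$, define a matrix $z(y)$ as follows.

* A covered cell $(\ell,j)$ receives $e_p[j]$, where $p$ is the least element of $Q$ with $\tau_j(p)=\ell$.
* An uncovered cell $(\ell,j)$ receives the coefficient of $T^{\ell-1}$ in the unique polynomial of degree less than $k$ that takes the value $c_p[j]$ at each $p\in Q_0$.

If $y$ is the restriction to $Q$ of the encoding of $z$, then $z(y)=z$.

A *box* is a product set $\prod_{p\in Q}A_p\subseteq\Sigma^Q$. For $E\subseteq[n]$, let $H(E)$ be the set of all $y\in\Sigma^Q$ for which the set represented by $z(y)$ meets $E$.

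**Claim.** $H(E)$ is an intersection of at most $|F|^b$ sets, each a union of at least one and at most $b|F|^k+k|F|^b$ boxes. This representation can be computed in fpt time.

*Proof.* For $\rho\in F^U$, let $W_\rho$ be the set of all $y$ with $z(y)|_U\ne\rho$. Let $M_\rho$ be the set of all $y$ such that, after the uncovered cells of $z(y)$ are overwritten by $\rho$, some row lies in $\nu^{-1}(E)$. Each $y$ lies outside $W_\rho$ for exactly one $\rho$, namely $\rho=z(y)|_U$. Therefore
$$H(E)=\bigcap_{\rho\in F^U}(W_\rho\cup M_\rho).$$

To write $W_\rho$ as a union of boxes, choose a cell $(\ell,j)\in U$ and values $(c_p[j])_{p\in Q_0}$ whose interpolation disagrees with $\rho$ at that cell. Prescribing these values defines a box. There is at least one such choice, and there are at most $b|F|^k$.

To write $M_\rho$ as a union of boxes, choose a row index $\ell$ and a vector $u\in\nu^{-1}(E)$ that agrees with $\rho$ on the uncovered cells of row $\ell$. For every covered cell $(\ell,j)$, prescribe $e_p[j]=u_j$, where $p$ is the position used to decode that cell. This defines a box, and there are at most $k|F|^b$ choices. ∎

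**The reduction.** The new variables are $[K]\times\Sigma$. Let $Y$ be the graph of a partial map $y$ defined on all of $Q$. Then $y|_Q$ lies in the box $\prod_{p\in Q}A_p$ exactly when $Y$ satisfies
$$\operatorname{miss}\bigl(\{(p,a):p\in Q,\ a\notin A_p\}\bigr).$$
By the claim, the condition $y|_Q\in H(E)$ is thus expressed by an antimonotone 3-normalized formula of fpt size.

Substitute this formula for each bottom gate $\bigvee_{u\in E}u$ of $\varphi$, and merge its top conjunction with the conjunction above it. The result $\varphi^Q$ is antimonotone and $t$-normalized. For $Y$ as above, $Y$ satisfies $\varphi^Q$ exactly when $z(y|_Q)$ represents a satisfying assignment of $\varphi$.

Let $\Phi$ be the conjunction of the clauses (1), with $P=[K]$, and of all formulas $\varphi^Q$ with $|Q|=k^2$. It can be computed in fpt time.

In a yes-instance, the encoding of a suitable matrix satisfies $\Phi$ and has weight $K$. Conversely, a satisfying assignment of weight at least $k^2$ is a partial map $y$ defined on some such $Q$. Then $z(y|_Q)$ represents a satisfying assignment of $\varphi$. Hence a no-instance yields $\operatorname{opt}(\Phi)<k^2\le g(K)$. ∎

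## 7. Clique: proof of Theorem 4

A graph can check only two positions at a time. We therefore combine our polynomial positions with the four-wise independence argument of [5]. This gives a polynomial gap, which we then amplify.

Let $G$ be a simple graph on $[n]$, with parameter $k$. Take $F$ and $\nu$ from Lemma 8 with $D=4$. Call $\beta,\beta'\in F$ *adjacent* if $\nu(\beta)\nu(\beta')$ is an edge of $G$. Adjacent elements are distinct.

Put $\gamma(\beta)=(1,\beta,\beta^2,\beta^3)$. By the Vandermonde determinant, the vectors $\gamma(\beta)$ for any at most four distinct elements $\beta\in F$ are linearly independent.

### Step 1: a polynomial gap

Let $P=(\mathcal A_4)^4$ and $q=|P|=2^{4^{k+1}}$. For $\ell\in[k]$, define the subspace
$$N_\ell=\{w\cdot\gamma(\xi_\ell):\ w\in\mathcal A_4\text{ does not involve }\xi_\ell\}\subseteq P .$$
It has $2^{4^{k-1}}=q^{1/16}$ elements.

The graph $G'$ has vertex set $P\times F^4$. Two vertices $(p,a)$ and $(p',a')$ are joined if $p\ne p'$ and both of the following conditions hold.

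* **(i)** If $p-p'\in N_\ell$ for some $\ell$, then $a-a'=\lambda\gamma(\beta)$ for some $\lambda,\beta\in F$.
* **(ii)** If $p-p'=u+u'$ with $u\in N_\ell\setminus\{0\}$, $u'\in N_{\ell'}\setminus\{0\}$ and $\ell\ne\ell'$, then $a-a'=\mu\gamma(\beta)+\mu'\gamma(\beta')$ for some nonzero $\mu,\mu'\in F$ and adjacent $\beta,\beta'$.

These conditions are symmetric, and $G'$ can be constructed in fpt time.

Suppose that $x_1,\dots,x_k$ form a clique in $G$, and choose $\alpha$ by Lemma 8. A nonzero element $w\gamma(\xi_\ell)$ of $N_\ell$ evaluates at $\alpha$ to $w(\alpha)\gamma(\alpha_\ell)$, with $w(\alpha)\ne0$. The $\alpha_\ell$ are pairwise adjacent. So $\{(p,p(\alpha)):p\in P\}$ is a clique of $G'$.

Conversely, suppose that $G'$ has a clique with more than $k^2q^{15/16}$ vertices. Their first coordinates are distinct. Apply Lemma 7 to the quotient maps $P\to P/N_\ell$. We obtain clique vertices $(p_0,a_0),\dots,(p_k,a_k)$, with distinct first coordinates, such that $p_\ell-p_0\in N_\ell\setminus\{0\}$ for all $\ell\in[k]$.

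By (i), we may fix $\lambda_\ell,\beta_\ell$ with $a_\ell-a_0=\lambda_\ell\gamma(\beta_\ell)$. For distinct $\ell,\ell'\in[k]$, condition (ii) gives
$$\lambda_\ell\gamma(\beta_\ell)-\lambda_{\ell'}\gamma(\beta_{\ell'})=a_\ell-a_{\ell'}=\mu\gamma(\beta)+\mu'\gamma(\beta'),$$
with $\mu,\mu'\ne0$ and $\beta,\beta'$ adjacent. Since $\beta\ne\beta'$, linear independence forces $\{\beta,\beta'\}=\{\beta_\ell,\beta_{\ell'}\}$. Thus $\nu(\beta_1),\dots,\nu(\beta_k)$ form a $k$-clique in $G$.

For $k\ge2$ we have $k^2\le2^{2^{2k-3}}=q^{1/32}$. So if $G$ has no $k$-clique, every clique of $G'$ has at most $q^{31/32}$ vertices.

### Step 2: amplification

We use a sampled graph product in the manner of Berman and Schnitger [13]. Fix an integer $h\ge1/\varepsilon$, and put $K=q^h$ and $m=32(h+1)$.

There is a matrix $(p_{ij})\in P^{K\times m}$ with the following property:

> For every $B\subseteq P$ with $|B|\le q^{31/32}$, fewer than $q$ rows have all their entries in $B$.

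Indeed, choose the entries independently and uniformly. A union bound over $B$ and over sets of $q$ row indices bounds the failure probability by
$$2^q\,K^q\,q^{-mq/32}=(2/q)^q<1.$$
Exhaustive search finds such a matrix deterministically, in time depending only on $k$.

The vertices of the output graph $G''$ are those tuples $(i,a_1,\dots,a_m)\in[K]\times(F^4)^m$ whose associated set $\{(p_{ij},a_j):j\in[m]\}$ is a clique of $G'$. Two vertices are joined if their indices $i$ differ and the union of their associated sets is a clique of $G'$. Since $m$ is constant, $G''$ can be constructed in fpt time.

If $G$ has a $k$-clique, then the vertices $(i,p_{i1}(\alpha),\dots,p_{im}(\alpha))$ for $i\in[K]$ form a $K$-clique of $G''$.

Suppose that $G$ has no $k$-clique, and consider any clique of $G''$. The union of its associated sets is a clique of $G'$, so its projection $B$ to $P$ has at most $q^{31/32}$ elements. The vertices of the clique use distinct row indices, and these rows have all their entries in $B$. The clique therefore has fewer than $q=K^{1/h}\le K^\varepsilon$ vertices. ∎

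## 8. Functional dependencies: proof of Theorem 5

A parsimonious reduction between enumeration problems consists of a polynomial-time map on instances and a polynomial-time bijection from the solutions of the new instance to those of the old one.

By [1, Theorem 3], enumerating minimal nontrivial functional dependencies is parsimoniously equivalent to the following problem. Given hypergraphs $\mathcal H_1,\dots,\mathcal H_d$, list all pairs $(i,T)$ such that $T$ is a minimal transversal of $\mathcal H_i$. It remains to reduce this problem to its special case $d=1$.

Discard every hypergraph that contains the empty edge, since it has no transversal. If none remains, output a hypergraph containing the empty edge. Otherwise, make the vertex sets disjoint and add a new isolated vertex $v_i$ to each $\mathcal H_i$. Let $V_i$ be the resulting vertex set, and put $V=\bigcup_iV_i$. The output hypergraph $\mathcal H$ on $V$ has as edges

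* all edges of all $\mathcal H_i$, and
* all pairs $\{u,v\}$ with $u\in V_i$, $v\in V_j$ and $i\ne j$.

A set is *independent* if it contains no edge. Minimal transversals are the complements of maximal independent sets. Because of the added pairs, a set is independent in $\mathcal H$ exactly when it lies in a single $V_i$ and is independent in $\mathcal H_i$.

Every maximal independent set of $\mathcal H_i$ contains $v_i$, so it cannot be extended in $\mathcal H$ by a vertex outside $V_i$. Hence the family of maximal independent sets of $\mathcal H$ is the disjoint union of the corresponding families of the $\mathcal H_i$. Taking complements,
$$(i,T)\longmapsto T\cup(V\setminus V_i)$$
is a bijection onto the minimal transversals of $\mathcal H$. To invert it in polynomial time, find the unique missing vertex $v_i$ and intersect with $V_i$. ∎

## 9. What remains open

The exponent of $n$ in the reductions for Theorems 1, 2 and 4 grows as $\varepsilon\to0$. They therefore do not cover every computable ratio. Theorem 3 covers every such ratio, but gives only W[2]-hardness for INDs. We leave open whether every computable ratio is W[3]-hard for INDs, and whether every computable ratio is W[1]-hard for Clique.
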